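# The additive energy of sets with few products

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a set of $N$ nonzero complex numbers with $|AA|\le MN$. We prove that its additive energy satisfies $\mathsf E(A)\ll M^6N^2$ and $\mathsf E(A)\le 3N^2+O(M^{24}N\log^2 2N)$. The proofs use heights and digit expansions, and need neither the Subspace Theorem nor a Freiman-type theorem. For real $A$ we also prove $\mathsf E(A)\ll_\varepsilon M^{11/10}N^{49/20+\varepsilon}$.

## 1. Introduction

Throughout, $A\subset\mathbb C^*$ is finite and nonempty, $N=|A|$, and $|AA|\le MN$. Put
$$\mathsf E(A)=\#\{(a,b,c,d)\in A^4:a+b=c+d\}.$$
Excluding $0$ changes the energy only by $O(N^2)$. Constants in $\ll$ and $O(\cdot)$ are absolute, and logarithms are natural. We write $X\lesssim Y$ if $X\ll_\varepsilon N^\varepsilon Y$ for every $\varepsilon>0$.

### Previous results

For real $A$, the best explicit bounds we know of are
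$$\mathsf E(A)\lesssim M^{7/3}N^{22/9},\qquad \mathsf E(A)\lesssim M^{8/5}N^{49/20},\qquad \mathsf E(A)\lesssim M^{27/25}N^{123/50}.\tag{1}$$
The first is the main theorem of Olmezov, Semchankau and Shkredov [OSS]. The second is due to Murphy, Rudnev, Shkredov and Shteinikov [MRSS]. The third is Bloom's bound [Bl, Theorem 1] combined with (8) below.

For very small $M$ more is known:
$$\mathsf E(A)\ll M^{C}N^2,\qquad \mathsf E(A)\ll N^2+M^{C'}N,\tag{2}$$
with unspecified constants $C,C'$. The first bound is due to Mudgal, building on work of Chang (see [Mu] and [HMS, §2.2]). The second follows from Harrison, Mudgal and Schmidt [HMS, Theorem 1.5].

Both combine the weak polynomial Freiman–Ruzsa theorem [GGMT] with bounds for unit equations, and this gives large exponents. A large box in a group of rank $\rho$ has $M\le 2^\rho$. The standard unit equation bounds for such a group are $2^{16\rho+8}$ in two unknowns [BS] and $24^{324(3\rho+4)}$ in three [AV]. These correspond to $C=16$ and $C'>4000$ before any loss from the structure theorem.

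### New results

**Theorem 1.** *Every $B\subseteq A$ satisfies $\mathsf E(B)\ll M^6|B|^2$. In particular,*
$$\mathsf E(A)\ll M^6N^2\qquad\text{and}\qquad |A\pm A|\,|AA|^6\gg |A|^8.$$

**Theorem 2.** *Let $A_1,A_2\subset\mathbb C^*$ be finite and nonempty, with $|A_iA_i|\le M_i|A_i|$. For every $t\ne0$,*
$$\#\{(a_1,a_2)\in A_1\times A_2:a_1+a_2=t\}\ll (M_1M_2)^3\log(2|A_1||A_2|).$$

**Theorem 3.** *The equation $a+b=c+d$ has $O(M^{24}N\log^2 2N)$ solutions in $A$ with $a+b\neq0$ and $a\notin\{c,d\}$. Hence*
$$\mathsf E(A)\le 3N^2+O(M^{24}N\log^2 2N).$$

For example, every set of positive reals with $|AA|\le N^{1.04}$ has $\mathsf E(A)=(2+o(1))N^2$.

**Theorem 4.** *If $A\subset\mathbb R$, then $\mathsf E(A)\lesssim M^{11/10}N^{49/20}$.*

For real sets these results combine as follows.

| Range of $M$ | $\mathsf E(A)\lesssim$ |
|---|---|
| $M\le N^{1/24}$ | $N^2$ (optimal) |
| $N^{1/24}\le M\le N^{1/18}$ | $M^{24}N$ |
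| $N^{1/18}\le M\le N^{9/98}$ | $M^6N^2$ |
| $N^{9/98}\le M\le N^{1/2}$ | $M^{11/10}N^{49/20}$ |

For every fixed $\delta>0$, this improves all three bounds in (1) by a power of $N$ throughout $1\le M\le N^{1/2-\delta}$. For $M\ge N^{1/2}$ those bounds are trivial. Relative to (2), what is new is the exponents $C=6$ and $C'=24$. We do not claim that these are optimal.

### Method and credit

Let $S$ be a set of solutions of $x+y=1$ in $A^2$, all of comparable height. Use them as digits to form the coordinatewise products $s_0s_1^4s_2^{16}\cdots s_{k-1}^{4^{k-1}}$. Small doubling allows at most $M^{6k}N^2$ such products. A gap principle lets us recover each digit of a typical product up to $O(1)$ choices. Letting $k\to\infty$ gives $|S|\ll M^6$.

Gap principles for unit equations, and the separate treatment of small and large heights, are classical [BS, ESS, AV]. Lemma 3.1 uses positivity of logarithmic energy, as in [FR]. Lemma 4.1 is in the spirit of Bukh's bounds for sums of dilates [Bu].

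Theorem 4 is independent of the others. It inserts a recent theorem of Cushman, Demeter and Wu [CDW] into the eigenvalue method of [Sh, MRSS].

Apart from textbook facts, Theorems 1–3 use only the following result.

**Petridis's lemma** [Pe]. *Let $A,X$ be finite nonempty subsets of an abelian group. Suppose $|XA|/|X|\le|X'A|/|X'|$ for all nonempty $X'\subseteq X$. Then $|XAC|\le\frac{|XA|}{|X|}|XC|$ for every finite set $C$.*

It implies Plünnecke's inequality: the $k$-fold product set of $A$ has at most $M^kN$ elements.

## 2. Heights

In Theorems 1–3 we may assume that all the numbers lie in a number field $K$. Indeed, let $Y$ be the finite set of numbers involved. Take the $\mathbb Q$-algebra generated by $Y$ and the inverses of all nonzero sums of at most four elements of $Y\cup-Y$. Its quotient by a maximal ideal is a number field. The quotient map preserves both vanishing and nonvanishing of these sums, and it does not enlarge product sets. No constant below depends on $K$.

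For a place $v$ of $K$, let $|\cdot|_v$ extend the usual or $p$-adic absolute value of $\mathbb Q$. For a finitely supported function $g$ on the places, write
$$\int g=\sum_v\frac{[K_v:\mathbb Q_v]}{[K:\mathbb Q]}\,g(v).$$
The infinite places have total mass $1$. The product formula says that $\int\log|a|_v=0$ for $a\in K^*$.

Let $n\in\{3,4\}$. Let $\mathcal V_n$ be the real vector space of tuples $Z=(Z_1,\dots,Z_n)$ of finitely supported real functions on the places, with every $\int Z_i=0$. Define
$$H(Z)=\int\max_iZ_i,\qquad \|Z\|=H(Z)+H(-Z)=\int\big(\max_iZ_i-\min_iZ_i\big).$$
The function $H$ is nonnegative, subadditive and positively homogeneous, and $\|\cdot\|$ is a seminorm. Since $\int\sum_i(\max_jZ_j-Z_i)=nH(Z)$, we have
$$H(Z)\le\|Z\|\le nH(Z),\qquad H(-Z)\le(n-1)H(Z).\tag{3}$$

A **point** is a tuple $x\in(K^*)^n$ with $x_n=1$ and $\sum_i x_i=0$, in which no proper nonempty subsum vanishes. Put
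$$\ell x=(\log|x_1|_v,\dots,\log|x_n|_v)\in\mathcal V_n.$$
Multiplying $x$ by a scalar does not change $H(\pm(Z-\ell x))$.

A **box** is a set $A_1\times\dots\times A_{n-1}\times\{1\}$, where the $A_i\subset K^*$ are finite and nonempty and $|A_iA_i|\le M_i|A_i|$. Its parameters are
$$L=\prod M_i,\qquad Q=\prod|A_i|.$$

## 3. Gap principles

On a set of size $m\ge2$, let $\mathbb E$ denote the average over elements and $\mathbb E'$ the average over ordered pairs of distinct elements. Put
$$\delta_m=\frac{1+\log m}{m-1},\qquad f(u)=\frac{u}{\max(1,|u|^2)}\quad(u\in\mathbb C).$$
At an infinite place we regard $K$ as a subfield of $\mathbb C$ through a corresponding embedding.

**Lemma 3.1.** *Let $z$ range over $m\ge2$ distinct elements of $K^*$, and set*
$$J=\mathbb E'\log\frac{|z-z'|_v}{|zz'|_v^{1/2}},\qquad G=\tfrac12\mathbb E'\big|\log|z/z'|_v\big|.$$
*At a finite place, $J\le G$. At an infinite place, $J\le G-|\mathbb Ef(cz)|^2+\delta_m$ for every $c>0$.*

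*Proof.* We have $J-G=\mathbb E'\log\big(|z-z'|_v/\max(|z|_v,|z'|_v)\big)$, which settles the finite places.

At an infinite place, rescale so that $c=1$. Write $z=e^{s+i\theta}$ and $w=e^{-|s-s'|+i(\theta-\theta')}$, so that $J-G=\mathbb E'\log|1-w|$.

The kernel $e^{-j|s-s'|}$ is positive semidefinite, so the mean of $w^j$ over all $m^2$ pairs is nonnegative for each $j\geq 1$. For $j=1$, write $e^{-|s-s'|}=\langle g_s,g_{s'}\rangle$ with unit vectors $g_s$. The mean of $w$ is then
$$|\mathbb Ee^{i\theta}g_s|^2\ge|\langle\mathbb Ee^{i\theta}g_s,g_0\rangle|^2=|\mathbb Ef(z)|^2.$$
Put $r=1-1/m$. The expansion $-\log|1-rw|=\sum_{j\ge1}r^j\operatorname{Re}(w^j)/j$ gives
$$-\sum_{z,z'}\log|1-rw|\ge m(m-1)|\mathbb Ef(z)|^2.$$
The diagonal contributes $m\log m$ to the left side. Finally, $|1-w|\le r^{-1/2}|1-rw|$, because $|1-rw|^2-r|1-w|^2=(1-r)(1-r|w|^2)\ge0$. Therefore
$$J-G\le-|\mathbb Ef(z)|^2+\frac{\log m}{m-1}+\frac12\log\frac m{m-1}.\qquad\square$$

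**Lemma 3.2.** *For $n=3$, every set of $m\ge2$ points satisfies*
$$\tfrac13\|\mathbb E\,\ell x\|\le\tfrac12\mathbb E'\|\ell x-\ell x'\|+\delta_m.$$

*Proof.* For distinct points $x,x'$, the three minors $x_ix_j'-x_jx_i'$ all equal $\pm\Delta$ for some $\Delta\ne0$. In particular, each ratio $x_i/x_j$ determines $x$.

Let $Y=\mathbb E\,\ell x$. At a place $v$, choose $k$ maximizing $Y_k(v)$, and let $i,j$ be the other indices. Lemma 3.1 for $z=x_i/x_j$ gives
$$\mathbb E'\log|\Delta|_v\le Y_1+Y_2+Y_3-\max_lY_l+\tfrac12\mathbb E'\big|\log|z/z'|_v\big|+\delta_m1_{v\mid\infty}.$$
Here $|\log|z/z'|_v|$ is at most the largest coordinate of $\ell x-\ell x'$ at $v$ minus the smallest. Integrating gives $H(Y)\le\frac12\mathbb E'\|\ell x-\ell x'\|+\delta_m$. Now use (3). $\square$

**Lemma 3.3.** *For $n\in\{3,4\}$ and $Z\in\mathcal V_n$, only $O(1)$ points satisfy $H(Z-\ell x)\le1/64$.*

*Proof.* Let $F$ be a set of $m\geq2$ such points. Suppose first that every ratio $x_i/x_j$ with $i\ne j$ is injective on $F$. This is automatic for $n=3$. Put
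$$W=Z-\ell x,\qquad \beta=\sum_i(\max_jW_j-W_i),$$
so that $\int\beta=nH(W)\le1/16$.

Let $J_{ij},G_{ij}$ be the quantities of Lemma 3.1 for $z=x_i/x_j$. They are symmetric in $i,j$, and $\int J_{ij}=0$. At each place,
$$\sum_{i<j}G_{ij}\le\sum_{i<j}\mathbb E|W_i-W_j|\le3\,\mathbb E\beta.$$

At an infinite place, choose $k$ maximizing $Z_k$. For $i\ne k$ put $\rho_i=e^{Z_i-Z_k}\le1$ and $u_i=x_i/(\rho_ix_k)$. Then $\sum_{i\ne k}\rho_iu_i=-1$. Also $\log|u_i|=W_k-W_i$, so $\sum_{i\neq k}\log^+|u_i|\le\beta$. Since $|f|\le1$ and $|u-f(u)|=2\sinh(\log^+|u|)$,
$$\Big|1+\sum_{i\ne k}\rho_if(u_i)\Big|\le\min(4,2\sinh\beta)\le3\beta.$$
The last step uses convexity and $2\sinh(4/3)<4$. Thus $\sum_{i\ne k}|\mathbb Ef(u_i)|\ge1-3\,\mathbb E\beta$. From $t^2\ge\frac23t-\frac19$ we get
$$\sum_{i\ne k}|\mathbb Ef(u_i)|^2\ge\tfrac13-2\,\mathbb E\beta.$$
Summing Lemma 3.1 over the pairs $\{i,j\}$ and integrating now gives
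$$0\le5\int\mathbb E\beta-\tfrac13+6\delta_m\le-\tfrac1{48}+6\delta_m.$$
Hence $m=O(1)$.

Now let $n=4$ and let $F$ be arbitrary. Consider the points of $F$ with $x_i=cx_j$ for a fixed $c$, which cannot be $-1$. Let $k,l$ be the other indices. After scaling, the triples $((1+c)x_j,x_k,x_l)$ are distinct points with $n=3$. They satisfy the hypothesis with centre $(Z_j+\log|1+c|_v,Z_k,Z_l)$, so there are $O(1)$ of them. A greedy choice therefore gives a subset of $F$ of size $\gg m$ on which every ratio is injective, and the first case applies. $\square$

For $n=4$, a **line** is a two-dimensional subspace of the hyperplane $\sum x_i=0$.

**Lemma 3.4.** *Let $n=4$, $Z\in\mathcal V_4$ and $w\ge0$. The points satisfying $H(\ell x-Z)\le w$ and $H(\ell x)>4w+1.1$ lie on at most $36$ lines.*

*Proof.* Otherwise we can greedily choose ten of them with no three on a line. For each of the $120$ triples, the four $3\times3$ minors equal $\pm\Delta$ with $\Delta\ne0$.

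At a place $v$, delete a column maximizing $Z_i(v)$ from the $10\times4$ matrix of these points. Write $\mu_x=\max_i(\ell x-Z)_i$, so that $|x_i|_v\le e^{Z_i+\mu_x}$. We claim that the mean of $\log|\Delta|_v$ over the triples is at most
$$\sum_iZ_i-\max_iZ_i+3\,\mathbb E\mu_x+1.1\cdot1_{v\mid\infty}.$$
At finite places this is the ultrametric inequality. At infinite places, divide each entry by $e^{Z_i+\mu_x}$. By Cauchy–Binet and Hadamard's inequality, the squared moduli of the $120$ resulting minors sum to at most $10^3$. The claim follows from Jensen's inequality, since $\frac12\log(1000/120)<1.1$.

Integrating gives $H(Z)\le3w+1.1$. Hence $H(\ell x)\le4w+1.1$, a contradiction. $\square$

## 4. Consequences of small doubling

In this section $S$ is a nonempty set of points in a box with parameters $L,Q$.

**Lemma 4.1.** *Let $q=2^s$ with $s\ge1$ an integer, and put*
$$\Sigma_k=\Big\{\sum_{j=0}^{k-1}q^{-j}\ell x^{(j)}:x^{(j)}\in S\Big\}.$$
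*Then $|\Sigma_k|\le L^{(s+1)k}Q$.*

*Proof.* Write $Y^{[e]}=\{y^e:y\in Y\}$. Given $A$ with $|AA|\le M|A|$, choose a nonempty $X\subseteq A$ minimizing $|XA|/|X|$.

The map $y\mapsto y^e$ is surjective and $e$-to-one on $\mathbb C^*$. Applying Petridis's lemma to the preimage of a finite set $C$ therefore gives
$$|X^{[e]}A^{[e]}C|\le M|X^{[e]}C|.$$
Since $X^{[2e]}\subseteq X^{[e]}A^{[e]}$, also $|X^{[2e]}C|\le M|X^{[e]}C|$.

Let $\Pi_0=\{1\}$ and $\Pi_{k+1}=A^{[q^k]}\Pi_k$. Using the second inequality $s$ times and the first once,
$$|X^{[q^{k+1}]}\Pi_{k+1}|\le M^s|X^{[q^k]}A^{[q^k]}\Pi_k|\le M^{s+1}|X^{[q^k]}\Pi_k|.$$
Thus $|\Pi_k|\le M^{(s+1)k}|A|$. Finally, $q^{k-1}\Sigma_k$ lies in the image under $\ell$ of $\Pi_k(A_1)\times\dots\times\Pi_k(A_{n-1})\times\{1\}$. $\square$

**Lemma 4.2.** *Let $s\ge1$ be an integer, and suppose $H(\ell x)\le R$ on $S$. Then for some $Z\in\mathcal V_n$, at least $|S|/(2L^{s+1})$ points of $S$ satisfy $H(Z-\ell x)\le R/(2^s-1)$.*

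*Proof.* Put $q=2^s$. By Lemma 4.1, some $k$ has $|\Sigma_{k+1}|\le2L^{s+1}|\Sigma_k|$. The map $S\times\Sigma_k\to\Sigma_{k+1}$ given by $(x,V)\mapsto\ell x+V/q$ then has a fibre of size at least $|S|/(2L^{s+1})$. The points $x$ in a fibre are distinct, and $H(V/q)\le R/(q-1)$. $\square$

**Lemma 4.3.** *Suppose that:*

1. *for each integer $j\ge4$, at most $T$ points of $S$ have $2^j\le\|\ell x\|<2^{j+1}$;*
2. *whenever $\|Z\|\ge10$, at most $D$ points of $S$ have $\|Z-\ell x\|\le\|Z\|/100$.*

*Then $O((T+DL)\log2Q)$ points of $S$ have $\|\ell x\|\ge16$.*

*Proof.* It suffices to bound the set $S^*$ of such points whose index $j$ lies in a fixed class modulo $10$. Put $k=\lceil\log2Q\rceil$ and assume $|S^*|>kT$. At least $(|S^*|-kT)^k/k!$ subsets of $S^*$ consist of $k$ points with distinct indices $j$.

Let $Z$ be the sum of the vectors $\ell x$ over such a subset, and let $y$ be its member of largest norm. Then $\|Z-\ell y\|\le\frac2{1023}\|\ell y\|$. By hypothesis 2, $Z$ determines $y$ up to $D$ choices. Subtracting $\ell y$ and repeating shows that each $Z$ arises from at most $D^k$ subsets.

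By Plünnecke's inequality there are at most $L^kQ\le(eL)^k$ possible sums $Z$. Hence $|S^*|\le kT+ekDL$. $\square$

## 5. Points of comparable height

**Proposition 5.1.** *Let $n=3$ and $R\ge1$. A box contains $O(L^3)$ points with $R\le1+\|\ell x\|<2R$.*

*Proof.* By Lemma 3.3 with $Z=0$, only $O(1)$ points have $\|\ell x\|\le1/64$. The remaining points split into $O(1)$ sets $S$, on each of which
$$0.999p\le\|\ell x\|\le p$$
for some $p\ge1/64$. Fix a nonempty such $S$ and put $P(x)=\ell x/p$.

Since $n=3$, we have
$$\|Z\|=\tfrac12\sum_{i<j}\int|Z_i-Z_j|,\tag{4}$$
a positive combination of absolute values of linear forms. Sending a real number $t$ to the indicator of the interval between $0$ and $t$ turns $|t-t'|$ into a squared $L^2$ distance. So there is a map $\phi$ from $\mathcal V_3$ to a real Hilbert space with
$$\phi(0)=0,\qquad|\phi(Z)-\phi(Z')|^2=\|Z-Z'\|.$$

**Step 1: recovering one digit.** Put $\eta=10^{-3}$. We claim that there is an absolute constant $D\geq1$ such that, whenever $\kappa\ge0.88$ and $\|Z\|\ge\kappa-\eta$, at most $D$ points of $S$ satisfy
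$$\|Z-P(x)\|\le(\kappa+\eta)/4.$$

Suppose that $m\ge2$ points do, and average over them. By the triangle inequality,
$$\|\mathbb EP\|\ge\tfrac34\kappa-\tfrac54\eta.$$
Let $P'$ be an independent copy of $P$. The mean minimizes the mean squared distance, so
$$\begin{aligned}\tfrac12\mathbb E\|P-P'\|&=\mathbb E|\phi(P)-\mathbb E\phi(P)|^2\le\mathbb E\big|\phi(P)-\tfrac9{10}\phi(Z)\big|^2\\&=\tfrac9{10}\mathbb E\|P-Z\|+\tfrac1{10}\mathbb E\|P\|-\tfrac9{100}\|Z\|\\&\le0.135\kappa+0.1+0.315\eta.\end{aligned}$$
Restricting to distinct pairs increases the left side by at most $1/m$. Lemma 3.2, divided by $p$, now gives
$$0.115\kappa\le0.1+\eta+\frac1m+64\delta_m.$$
Since $0.115\kappa\ge0.1012>0.1+\eta$, we get $m=O(1)$.

**Step 2: a subset on which norms concentrate.** Put $\gamma=10^{-7}$. We find $S'\subseteq S$ with $|S'|\gg|S|$ such that, for all $0<c\le1$ and $\|V\|\le2$,
$$\mathbb E_{x\in S'}\Big|\,\|cP(x)+V\|-\mathbb E_{y\in S'}\|cP(y)+V\|\,\Big|\le5\gamma.\tag{5}$$

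Let $\Phi(x)=(\phi(P(x)),\|P(x)\|)$, so that $|\Phi|^2\le2$. Start with $S$. Suppose that on the current set some unit vector $e$ has $\mathbb E|g|>\gamma$, where $g=\langle\Phi-\mathbb E\Phi,e\rangle$.

Since $\mathbb Eg=0$ and $|g|\le3$, both $\{g>0\}$ and $\{g\le0\}$ have relative density at least $\gamma/6$. The weighted average of the squared norms of their $\Phi$-means is at least $|\mathbb E\Phi|^2+(\mathbb E|g|)^2$. We may therefore pass to one of these parts and increase $|\mathbb E\Phi|^2$ by at least $\gamma^2$.

This process stops within $2/\gamma^2$ steps. The final set $S'$ has $|S'|\gg|S|$, and $\mathbb E|g|\le\gamma$ on $S'$ for every unit vector $e$. Now
$$\|P(x)+V\|=\big\langle\Phi(x),(-2\phi(-V),1)\big\rangle+\|V\|,$$
and the vector $(-2\phi(-V),1)$ has length at most $1+2\|V\|$. Apply this with $V/c$ in place of $V$ and multiply by $c$. The left side of (5) is then at most $\gamma(c+2\|V\|)\le5\gamma$.

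**Step 3: the typical norm of an expansion.** Let $P_0,P_1,\dots$ be independent copies of $P(x)$ with $x$ uniform in $S'$, and put
$$\kappa=\mathbb E\Big\|\sum_{j\ge0}4^{-j}P_j\Big\|.$$
We show that $\kappa\ge0.88$.

For $a,b\ge0$ we have $\min(a,b/4)+\min(b,a/4)\le\frac58\sqrt{ab}$. To check this, assume $a\le b$ and separate the cases $b\le4a$ and $b\ge4a$.

Let $X,Y$ be independent, identically distributed, bounded real random variables, with positive and negative parts $X^\pm,Y^\pm$. Cauchy–Schwarz gives
$$\mathbb E\sqrt{X^+}\;\mathbb E\sqrt{X^-}\le\sqrt{\mathbb P(X>0)\,\mathbb P(X<0)\,\mathbb EX^+\,\mathbb EX^-}\le\tfrac14\mathbb E|X|.$$
Consequently,
$$\begin{aligned}\mathbb E|X+Y/4|&=\tfrac54\mathbb E|X|-2\,\mathbb E\big[\min(X^+,Y^-/4)+\min(Y^-,X^+/4)\big]\\&\ge\big(\tfrac54-\tfrac5{16}\big)\mathbb E|X|=\tfrac{15}{16}\mathbb E|X|.\end{aligned}$$
Applying this to each linear form in (4), and then using the triangle inequality,
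$$\tfrac{15}{16}\cdot0.999\le\mathbb E\|P_0+P_1/4\|\le\kappa+\kappa/16.$$
Thus $\kappa\ge\frac{15}{17}\cdot0.999>0.88$.

**Step 4: counting expansions.** For $\|V\|\le4/3$ define
$$\Psi_i(V)=\mathbb E\Big\|\sum_{j<i}4^{-j}P_j+4^{-i}V\Big\|.$$
Then
$$\Psi_0(V)=\|V\|,\qquad\Psi_{i+1}(V)=\mathbb E_{x\in S'}\Psi_i(P(x)+V/4),\qquad|\Psi_{10}(V)-\kappa|\le\tfrac83\,4^{-10}.$$
Call $x\in S'$ *admissible for $V$* if
$$|\Psi_i(P(x)+V/4)-\Psi_{i+1}(V)|\le100\gamma\qquad(0\le i<10).\tag{6}$$
Condition on $P_0,\dots,P_{i-1}$ and apply (5) with $c=4^{-i}$. This shows that, for each $i$, the left side of (6) has mean at most $5\gamma$ over $x$. By Markov's inequality, at least half of $S'$ is admissible for any given $V$.

Starting from $Z^{(0)}=0$, choose $x^{(j)}$ admissible for $Z^{(j-1)}$ and set
$$Z^{(j)}=P(x^{(j)})+Z^{(j-1)}/4.$$
All these vectors have norm at most $4/3$, and there are at least $(|S'|/2)^k$ such sequences $x^{(1)},\dots,x^{(k)}$.

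For $j\ge10$, ten applications of (6) give $|\Psi_0(Z^{(j)})-\Psi_{10}(Z^{(j-10)})|\le1000\gamma$. Hence
$$\big|\,\|Z^{(j)}\|-\kappa\,\big|\le\eta\qquad(j\ge10).\tag{7}$$
For $j\ge11$, (7) gives $\|Z^{(j)}\|\ge\kappa-\eta$ and $\|Z^{(j)}-P(x^{(j)})\|\le(\kappa+\eta)/4$. By Step 1, $Z^{(j)}$ determines $x^{(j)}$ up to $D$ choices, and each choice determines $Z^{(j-1)}$.

So each value of $Z^{(k)}$ comes from at most $D^k|S'|^{10}$ sequences. Since $pZ^{(k)}\in\Sigma_k$ with $q=4$, Lemma 4.1 gives
$$(|S'|/2)^k\le D^k|S'|^{10}L^{3k}Q.$$
Taking $k$th roots and letting $k\to\infty$ yields $|S'|\le2DL^3$. Hence $|S|\ll L^3$. $\square$

## 6. Proofs of Theorems 1–3

Dilating a set changes neither its size nor the size of its product set.

**Proof of Theorem 1.** Write an additive quadruple in $B$ as $(y_1,y_2,y_3,y_4)=(a,b,-c,-d)$, so that $\sum y_i=0$. At most $3|B|^2$ quadruples have a vanishing sum of two coordinates. Consider any other quadruple, and put
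$$h_{ij}=\int\log\max(|y_i|_v,|y_j|_v),\qquad e_{ij}=1+h_{ij}.$$
Thus $h_{ij}$ is the Weil height of $y_i/y_j$, and it satisfies the triangle inequality.

In each of the three pairings $\{ij,kl\}$ of the indices, select a pair with the smaller value of $e$. Let $g$ be the largest of the three selected values. Any two selected pairs intersect, so the three form a star or a triangle.

For a star, every $e_{ij}\le2g$. For a triangle, say on $\{1,2,3\}$, the identity $-y_4/y_1=1+y_2/y_1+y_3/y_1$ gives $h_{14}\le h_{12}+h_{13}+\log3$. So $e_{14}\le3g$, and likewise $e_{24},e_{34}\le3g$. In both cases the pairing attaining $g$ can be labelled so that
$$e_{ij}\le e_{kl}\le3e_{ij}.$$

Fix these indices and the values $y_i,y_j$, which can be done in $O(|B|^2)$ ways. Put $t=y_i+y_j\ne0$. Then $x=(y_k/t,y_l/t,1)$ is a point in a fixed box with $L=M^2$. It satisfies $h_{kl}\le H(\ell x)\le h_{kl}+\log2$, so (3) gives
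$$e_{ij}\le1+\|\ell x\|\le12e_{ij}.$$
By Proposition 5.1 there are $O(M^6)$ choices for $x$. This proves the energy bound. The bound for $|A\pm A|$ follows from $|A\pm A|\,\mathsf E(A)\ge N^4$. $\square$

**Proof of Theorem 2.** The solutions correspond to the points $(-a_1/t,-a_2/t,1)$ of a box with $L=M_1M_2$. By Proposition 5.1, $O(L^3)$ of them have $\|\ell x\|<16$, and hypothesis 1 of Lemma 4.3 holds with $T\ll L^3$.

If $m\ge2$ points lie within $\|Z\|/100$ of $Z$, then Lemma 3.2 gives $0.33\|Z\|\le0.01\|Z\|+\delta_m$. So hypothesis 2 holds with $D=O(1)$, and Lemma 4.3 completes the proof. $\square$

**Proof of Theorem 3.** Fix $d\in A$. The solutions in question correspond to the points $(-a/d,-b/d,c/d,1)$ of a box with $n=4$ and $L=M^3$. We show that this box contains $O(M^{24}\log^22N)$ points.

*Points on a line.* On a line containing a point, the four coordinates are nonzero linear forms that span the dual space. If they fell into only two proportionality classes, the sum over each class would vanish, contrary to the definition of a point. So some $x_i,x_j,x_4$ are pairwise nonproportional.

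Thus $x_4=\alpha x_i+\alpha'x_j$ on the line, with $\alpha\alpha'\ne0$, and $(x_i,x_j)$ determines $x$. By Theorem 2, every line contains at most $\Lambda$ points of the box, where $\Lambda\ll M^6\log2N$.

*Small heights.* Apply Lemma 4.2 with $s=7$ to the points with $H(\ell x)\le1.9$. Since $1.9/127<1/64$, Lemma 3.3 shows that there are $O(L^8)=O(M^{24})$ of them.

*One range of larger heights.* Let $R\ge1.9$, and let $S$ consist of the points with $R<H(\ell x)\le1.01R$. By Lemma 4.2 with $s=5$ and by (3), there is a $Z$ such that at least $|S|/(2L^6)$ of them satisfy
$$H(\ell x-Z)\le3\cdot1.01R/31\le R/10.$$
Since $0.4R+1.1<R$, Lemma 3.4 places these points on at most $36$ lines. Hence $|S|\ll L^6\Lambda\ll M^{24}\log2N$.

*All heights.* By (3) and the last two estimates, each dyadic range of $\|\ell x\|$, and also the range $\|\ell x\|<16$, contains $O(M^{24}\log2N)$ points.

Suppose $\|Z\|\ge10$ and $\|Z-\ell x\|\le w:=\|Z\|/100$. Then $H(\ell x-Z)\le w$ and $H(\ell x)\ge0.99\|Z\|/4>4w+1.1$. By Lemma 3.4, hypothesis 2 of Lemma 4.3 holds with $D=36\Lambda$. That lemma gives the required count.

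Summing over $d$, and adding the at most $3N^2$ excluded quadruples, proves the theorem. $\square$

## 7. Proof of Theorem 4

Now $A\subset\mathbb R\setminus\{0\}$. Let $r_{X\pm Y}$ denote representation functions. Put $r=r_{A-A}$ and
$$\mathsf E(X,Y)=\sum_zr_{X+Y}(z)^2,\qquad\mathsf E_3=\sum_zr(z)^3,\qquad\mathsf T(X)=\sum_zr_{X+X+X}(z)^2.$$

We use two known results. The first is a standard consequence of the Szemerédi–Trotter theorem (see [Bl, §3]): for every finite $B\subset\mathbb R$,
$$\sum_zr_{A+B}(z)^3\lesssim M^2N|B|^2.\tag{8}$$
In particular $\mathsf E_3\lesssim M^2N^3$, and Cauchy–Schwarz gives $\mathsf E(A,B)\lesssim MN|B|^{3/2}$.

The second is [CDW, Theorem 1.1]. For a finite set $Y$ on the graph of a strictly convex function, the equation $y_1+y_2+y_3=y_4+y_5+y_6$ has $O_\varepsilon(|Y|^{3+\varepsilon})$ solutions in $Y$.

**Lemma 7.1.** $\mathsf T(A)\lesssim M^2N^4$.

*Proof.* For a set $B$ of positive reals, apply [CDW] to $\{(\log b,b):b\in B\}$. Cauchy–Schwarz over the value of the triple product gives
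$$\mathsf T(B)\ll_\varepsilon|BBB|\,|B|^{3+\varepsilon}.$$
The quantity $\mathsf T^{1/6}$ is the $L^6$ norm of a Fourier transform, so it is subadditive on disjoint unions. The displayed bound therefore holds for every finite $B\subset\mathbb R\setminus\{0\}$.

Let $A'\subseteq A$ have size $m\geq1$. While more than $m/2$ of its elements remain, remove a nonempty subset $X$ of the remainder that minimizes $|XA|/|X|$. This ratio is at most $2MN/m$, so Petridis's lemma gives $|XAA|\le(2MN/m)^2|X|$.

The union $B$ of the removed sets has $|B|\ge m/2$ and $|BBB|\le4M^2N^2/m$. Hence $\mathsf T(B)\lesssim M^2N^4$. Iterating partitions $A$ into $O(\log2N)$ such sets, and subadditivity finishes the proof. $\square$

Write $\mathsf E=\mathsf E(A)$. By dyadic pigeonholing there is $\Delta\geq1$ such that the symmetric set $U=\{z:\Delta\le r(z)<2\Delta\}$ has $\Delta^2|U|\gtrsim\mathsf E$. Then
$$\Delta\lesssim\frac{\mathsf E_3}{\mathsf E}\lesssim\frac{M^2N^3}{\mathsf E},\qquad\mathsf E(A,U)\le\frac{\mathsf T(A)}{\Delta^2}\lesssim\frac{M^2N^4}{\Delta^2}.\tag{9}$$
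We estimate $\Xi=\sum_{u,u'\in U}r(u-u')^2$ in two ways.

*Lower bound.* Consider the symmetric matrices $\mathbf U=(1_U(a-b))$ and $\mathbf R=(r(a-b))$, indexed by $A$. The matrix $\mathbf R$ is a Gram matrix, and $\mathbf R\ge\Delta\mathbf U$ entrywise. The top eigenvalue $\mu$ of $\mathbf U$ is at least $\Delta|U|/N$, and it has a nonnegative unit eigenvector $\psi$. Thus
$$\operatorname{tr}(\mathbf U^2\mathbf R)\ge\mu^2\langle\mathbf R\psi,\psi\rangle\ge\Delta\mu^3.$$
Put $c(u,u')=|A\cap(A+u)\cap(A+u')|$. The trace equals $\sum_{u,u'\in U}r(u-u')c(u,u')$, and the sum of $c(u,u')^2$ over all $u,u'$ is $\mathsf E_3$. Cauchy–Schwarz gives
$$\frac{\mathsf E^6}{\Delta^4N^6}\lesssim\Delta^2\mu^6\le\mathsf E_3\,\Xi.\tag{10}$$

*Upper bound.* Put $\tau_0=M^{4/5}N^{3/5}$. By (9), the terms of $\Xi$ with $r(u-u')<\tau_0$ contribute at most
$$\tau_0\,\mathsf E(A,U)\lesssim M^{14/5}N^{23/5}\Delta^{-2}.$$
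For $\tau\ge\tau_0$ let $B_\tau=\{z:\tau\le r(z)<2\tau\}$, so that $|B_\tau|\lesssim M^2N^3\tau^{-3}$. Each $u\in U$ has at least $\Delta$ representations as $a-b$. By Cauchy–Schwarz, the terms with $u-u'\in B_\tau$ therefore contribute at most
$$4\tau^2\Delta^{-1}\,\mathsf E(A,U)^{1/2}\,\mathsf E(A,B_\tau)^{1/2}\lesssim M^3N^{19/4}\tau^{-1/4}\Delta^{-2}.$$
Summing over $\tau=2^j\tau_0$ gives $\Xi\lesssim M^{14/5}N^{23/5}\Delta^{-2}$.

Inserting this in (10) yields $\mathsf E^6\lesssim M^{24/5}N^{68/5}\Delta^2$. The first inequality of (9) then gives $\mathsf E^8\lesssim M^{44/5}N^{98/5}$, which is Theorem 4. $\square$
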